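\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title{Ritt's division theorem for ideals\\ and Artin approximation for elementary functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[te]{Remark}
\newtheorem{ex}[te]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\bM}{\overline{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bfm}{\overline{\mathfrak{m}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
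\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\maketitle

\begin{abstract}
We extend Ritt's division theorem, in its local form, to all ideals and modules of exponential polynomials, in any number of variables and with arbitrary frequencies. The quotients of exponential polynomials that are holomorphic at a point turn out to form an excellent regular local ring, whose completion is the ring of formal power series. We prove the same for the elementary functions of Liouville, and we deduce that they satisfy Artin approximation, although they do not satisfy Weierstrass preparation.
\end{abstract}

\section{Introduction}

A theorem of Ritt \cite{Ri} says that a quotient of two exponential sums in one variable, if it is entire, is again an exponential sum. Berenstein and Dostal \cite{BD} extended it to several variables and to polynomial coefficients, where one has to allow a polynomial denominator, as in $(e^z-1)/z$. These are results on principal ideals. For several generators the problem is the following: if an exponential polynomial is a combination of other ones with holomorphic coefficients, can the coefficients be chosen among the holomorphic quotients of exponential polynomials? The same can be asked about the relations among the generators, which are the compatibility conditions of a system of differential-difference equations.

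As far as we know, a complete theory has been available only for a single exponential. It is due to Gl\"using-L\"uerssen \cite{GL} in one variable and to Matsubara-Heo \cite{MH} in several. For incommensurable frequencies in one variable, Habets \cite{Ha} treated matrices of full row rank. Berenstein and Yger \cite{BY} studied special classes of ideals, with coefficients in the much larger Paley--Wiener algebra. The power series lying in the field generated by $z_1,z_2,e^{z_1},e^{z_2}$ are described in \cite{HRW}, by an argument which is specific to dimension two.

Let $V$ be a $\QQ$-vector space of linear forms on $\CC^n$, for instance the space of all of them. The \emph{exponential polynomials} with frequencies in $V$ are the finite sums
$$\sum_{\lambda\in V}p_\lambda(z)\,e^{\lambda(z)},\qquad p_\lambda\in\CC[z_1,\ldots,z_n].$$
They form a ring $R$. Let $H$ be the ring of the entire functions of the form
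$$\frac{f}{(\lambda_1-c_1)\cdots(\lambda_k-c_k)},\qquad f\in R,\quad \lambda_i\in V\setminus\{0\},\quad c_i\in\CC,\quad k\geq 0.$$

We solve the problem above at every point $a\in\CC^n$, with no hypothesis on $n$, on $V$ or on the zero set. If a linear system $\Phi y=g$ with entries in $H$ has a formal solution at $a$, then there are $u\in H$ and a vector $v$ with entries in $H$ such that
$$\Phi v=u\,g,\qquad u(a)\neq 0.$$
For ideals with more than one generator the factor $u$ cannot be removed (Example \ref{mult}). The reason behind this result is that the localization of $H$ at $a$ is an excellent regular local ring with completion $\CC[[z-a]]$.

We also solve the nonlinear problem. Let $\cE$ be the ring of the germs holomorphic at $0\in\CC^n$ which are \emph{elementary}, i.e.\ which can be written by means of algebraic operations, exponentials and logarithms. The formula may be singular at the origin, as for $\cos\sqrt{z_1z_2}$. We prove that $\cE$ is an excellent Henselian regular local ring. Hence every formal solution of a system of polynomial equations over $\cE$ can be approximated to any order by elementary solutions. For algebraic functions this is Artin's theorem \cite{Ar}. Its extensions to other classes of power series, such as the differentially algebraic ones (\cite{DL}, \cite{vdD}), rest on Weierstrass division, which fails in $\cE$ (Remark \ref{lambert}).

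Our method is to adjoin one exponential or logarithm at a time. Ax's theorem \cite{Ax} shows that flatness can fail only along the hypersurfaces on which the exponents satisfy a rational linear relation. This way of controlling intersections of excessive dimension is familiar from the work of Zilber \cite{Zi}. We then restore flatness by affine blow-ups over these hypersurfaces. For a single hypersurface this is the approximation construction of Heinzer, Rotthaus and Wiegand \cite{HRW}. Here there are in general infinitely many, all passing through the same point, and Newton interpolation allows us to treat them together.

\bigskip

Section 2 fixes the notation and recalls the transcendence results that we need. Section 3 introduces the class of \emph{admissible} rings, on which the induction runs. Section 4 shows how to adjoin an exponential or a logarithm to such a ring. Section 5 contains the main result (Theorem \ref{main}) and its applications to entire solutions, to differential-difference systems and to zero sets.

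\section{Basic definitions and examples}

\subsection{Exponential polynomials}

We write $z=(z_1,\ldots,z_n)$ and $\partial_i=\partial/\partial z_i$. Let $\cO_a$ be the ring of holomorphic germs at $a\in\CC^n$. Set $\cO\doteq\cO_0$, and let $\fm$ be its maximal ideal. With $V$, $R$ and $H$ as in the Introduction, we define
$$H_a\doteq\{v/u\mid u,v\in H,\ u(a)\neq 0\}\subseteq\cO_a.$$
The \emph{iterated exponential polynomials} are the elements of the smallest ring of entire functions which contains $\CC[z]$ and is closed under $f\mapsto e^f$. This ring, like $R$ and $H$, is invariant under translations.

\begin{ex}\label{mult}
Take $n=1$, let $V$ contain $z$ and $\sqrt2\,z$, and set
$$f_1=e^z-2,\qquad f_2=e^{\sqrt2\,z}-3.$$
These functions have no common zero, because $2^{\sqrt2}\neq 3$. Hence they generate the unit ideal of every $\cO_a$. If they generated the unit ideal of $H$, then $f_1R+f_2R$ would contain a nonzero polynomial. But $R$ is the group algebra of $V$ over $\CC[z]$, and there is a character $V\to\CC^*$ sending $z$ to $2$ and $\sqrt2\,z$ to $3$. It defines a homomorphism of $\CC[z]$-algebras $R\to\CC[z]$ which kills $f_1$ and $f_2$, a contradiction.
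\end{ex}

\subsection{Pure subrings}

We say that a subring $B\subseteq\cO$ is \emph{pure} (short for cyclically pure) if it contains $\CC[z]$ and
$$I\cO\cap B=I\quad\mbox{for every ideal } I\subseteq B.$$
Notice that $B$ is pure as soon as each of its finite subsets lies in a pure ring contained in $B$.

\begin{lem}\label{pure}
A pure ring $B$ is a regular local ring of dimension $n$ with completion $\CC[[z]]$, and $\cO$ is faithfully flat over $B$. If $B$ is stable under $\partial_1,\ldots,\partial_n$, then it is excellent.
\end{lem}

\begin{proof}
The map $I\mapsto I\cO$ is injective, so $B$ is Noetherian. An element of $B\setminus\fm$ generates the unit ideal of $\cO$, hence of $B$; so $B$ is local. Since $\fm^k\cap B=(z)^kB$ and $B$ contains the polynomials, the map $B/(z)^kB\to\cO/\fm^k$ is bijective for every $k$. Thus $B\to\cO$ is an isomorphism on completions, and the first statement follows.

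The second one is Matsumura's criterion \cite[Theorem 102]{Ma}: a regular local $\CC$-algebra of dimension $n$ with residue field $\CC$ is excellent if it has elements $z_1,\ldots,z_n$ and $\CC$-derivations $\partial_1,\ldots,\partial_n$ with $\partial_iz_j=\delta_{ij}$.
\end{proof}

\subsection{Covers and elementary germs}

Let $M\doteq\Frac\cO$, let $\bM$ be an algebraic closure of $M$, and let $\cG$ be the Galois group of $\bM$ over $M$. The derivations $\partial_i$ extend uniquely to $\bM$, with field of constants $\CC$. Let $\bO$ be the integral closure of $\cO$ in $\bM$. Since $\cO$ is Henselian, $\bO$ is a Henselian local ring. We denote its maximal ideal by $\bfm$; its residue field is $\CC$.

A \emph{cover} is a normal ring $S$, finite over $\cO$, with $\cO\subseteq S\subseteq\bO$. It is the local ring of a normal analytic germ of dimension $n$. In particular it is Henselian, and $\hgt\fP+\dim S/\fP=n$ for every prime $\fP$. Every finite subset of $\bO$ lies in a cover.

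Elements of the maximal ideal $\fm_S$ can be substituted into convergent power series. The result is the $\fm_S$-adic limit of the values of the Taylor polynomials, so substitution commutes with $\cG$ and with reduction modulo a prime. In particular $e^x$ and $\log(1+x)$ are defined for every $x\in\bfm$. They obey the usual rules of differentiation, because the $z_i$ are local coordinates at the general point of a cover.

In a differential field, an \emph{exponential pair} is a pair $(g,w)$ with $w\neq0$ and $\partial_iw=w\,\partial_ig$ for all $i$. We fix an algebraically closed differential field $\Omega\supseteq\bM$, with constants $\CC$, in which every $g$ and every $w\neq0$ can be completed to an exponential pair. Such a field is obtained by iterating algebraic closures and Picard--Vessiot extensions. Let $\EE$ be the smallest algebraically closed subfield of $\Omega$ which contains $\CC(z)$, and which contains both members of an exponential pair whenever it contains one. This is a differential field. The ring of \emph{elementary germs} is
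$$\cE\doteq\EE\cap\cO.$$

\begin{re}
This is the usual notion. Suppose that $f\in\cO$ is given by an elementary formula on some nonempty open subset of a polydisc of convergence, and let $L$ be the differential field generated by $f$ over $\CC(z)$. The subformulas generate a differential field with constants $\CC$, obtained from $L$ by algebraic, exponential and logarithmic extensions. By the uniqueness of Picard--Vessiot extensions, the inclusion $L\subseteq\Omega$ extends to this field step by step. Hence $f\in\cE$. Conversely, Lemma \ref{alltowers} will give a formula for every element of $\cE$.
\end{re}

\begin{re}\label{lambert}
The Weierstrass polynomial of $z_2e^{z_2}-z_1$ with respect to $z_2$ is $z_2-W(z_1)$, where $W$ is the Lambert function. This function is not elementary \cite{BCDJ}. So the preparation theorem and the implicit function theorem both fail in $\cE$.
\end{re}

\subsection{The theorems of Ax and Rosenlicht}

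We write $\td$ for the transcendence degree over $\CC$. The following is \cite[Theorem 3]{Ax}.

\begin{te}[Ax]\label{ax}
Let $(g_1,w_1),\ldots,(g_k,w_k)$ be exponential pairs in a differential field with constants $\CC$. If the $g_j$ are linearly independent over $\QQ$ modulo $\CC$, then
$$\td\CC(g_1,w_1,\ldots,g_k,w_k)\geq k+\operatorname{rank}(\partial_ig_j).$$
\end{te}

We will use it in this form.

\begin{lem}\label{axloc}
Let $T$ be a local analytic algebra which is a domain, and let $t_1,\ldots,t_r$ be a system of parameters of $T$. If $h_1,\ldots,h_k\in\fm_T$ are linearly independent over $\QQ$, then
$$\td\CC(t_1,\ldots,t_r,h_1,e^{h_1},\ldots,h_k,e^{h_k})\geq r+k.$$
\end{lem}

\begin{proof}
The ring $T$ is finite over $\CC\{t_1,\ldots,t_r\}$. So the derivations $\partial/\partial t_i$ extend to $\Frac T$, with constants $\CC$, and $(h,e^h)$ is an exponential pair for every $h\in\fm_T$. Since $\CC$ is uncountable, we can choose $c_i\in\CC^*$ such that $h_1,\ldots,h_k,c_1t_1,\ldots,c_rt_r$ are linearly independent over $\QQ$. They lie in $\fm_T$, hence they are also independent modulo $\CC$, and their Jacobian matrix has rank $r$. By Theorem \ref{ax}, these elements and their exponentials generate a field of transcendence degree at least $k+2r$. Now discard the $r$ generators $e^{c_it_i}$.
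\end{proof}

For $m\in\mathbb{Z}^k$ we set $w^m\doteq\prod_j w_j^{m_j}$ and $m\cdot g\doteq\sum_j m_jg_j$.

\begin{te}[Rosenlicht]\label{ros}
Let $L\subseteq L'$ be differential fields with constants $\CC$. Let $(g_1,w_1),\ldots,(g_k,w_k)$ be exponential pairs in $L'$ which generate over $L$ a field of transcendence degree less than $k$. Then there are $s\geq1$, complex numbers $b_1,\ldots,b_s$ linearly independent over $\QQ$, and nonzero vectors $m^{(1)},\ldots,m^{(s)}\in\mathbb{Z}^k$ such that
$$w^{m^{(1)}},\ \ldots,\ w^{m^{(s)}},\quad \sum_l b_l\,(m^{(l)}\cdot g)$$
are algebraic over $L$.
\end{te}

Indeed, \cite[Theorem 1]{Ros} gives a nontrivial relation $\sum c_j(dw_j/w_j-dg_j)=0$, with $c_j\in\CC$, among the K\"ahler differentials of $L'$ over $L$. One takes for $b_1,\ldots,b_s$ a basis of the group generated by the $c_j$, and applies \cite[Proposition 4]{Ros}.

\section{Admissible rings}

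\subsection{Definition}

We denote by $k(\fp)$ the residue field at a prime $\fp$. Let $S$ be a cover, let $A\subseteq S$ be a Noetherian local ring containing $\CC[z]$, and let $\Lambda\subseteq\fm_A$ be a $\QQ$-vector space of finite dimension. We call the triple $(A,S,\Lambda)$ \emph{admissible} if:
\begin{itemize}
\item[(a)] the map $A\to S$ is flat with Cohen--Macaulay fibres, and $\fm_AS=\fm_S$;
\item[(b)] for every prime $\fp$ of $A$,
$$\hgt\fp+\td k(\fp)\leq n+\dim_\QQ\Lambda/(\Lambda\cap\fp);$$
\item[(c)] $e^\gamma\in A$ for every $\gamma\in\Lambda$.
\end{itemize}
Condition (b) says that, on every subvariety, the exponents in $\Lambda$ account for all the transcendence degree in excess of the dimension.

\begin{ex}\label{base}
The triple $(\CC[z]_{(z)},\cO,0)$ is admissible. The fibres are Cohen--Macaulay because the map is flat and $\cO$ is Cohen--Macaulay, and (b) holds with equality.
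\end{ex}

\begin{re}\label{ff}
Condition (a) has the following consequences.
\begin{enumerate}
\item The map $A\to S$ is faithfully flat. Both residue fields are $\CC$, so it is an isomorphism on completions.
\item We have $IS\cap A=I$ for every ideal $I$. Applied to principal ideals, this gives $\Frac(A)\cap S=A$. Since $S$ is normal, also $\Frac(A)\cap\bO=A$.
\item If $\fP$ is a minimal prime of $\fp S$, then $\fP\cap A=\fp$ and $\hgt\fP=\hgt\fp$.
\end{enumerate}
\end{re}

\subsection{\'Etale and finite extensions}

\begin{lem}\label{etale}
Suppose that $(A,S,\Lambda)$ satisfies {\rm(a)} and {\rm(b)}. Let $A'$ be either the Henselization of $A$, or the local ring obtained by adjoining to $A$ all the roots $u^{1/N}\in1+\fm_S$ of an element $u\in1+\fm_A$ and localizing. Then $A'\subseteq S$, and $(A',S,\Lambda)$ satisfies {\rm(a)} and {\rm(b)}.
\end{lem}

\begin{proof}
In the second case, let us first define $A'$ as the direct limit of the localizations of $A[X]/(X^N-u)$ at $(\fm_A,X-1)$. Then in both cases $A'$ is a direct limit of local \'etale $A$-algebras with residue field $\CC$. It has the same Henselization as $A$, so it is Noetherian with the same completion as $A$. Since $S$ is Henselian, there is a unique local map of $A$-algebras $A'\to S$. It is an isomorphism on completions, hence faithfully flat and injective.

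Let $\fp'$ be a prime of $A'$ and $\fp\doteq\fp'\cap A$. Then $\hgt\fp'=\hgt\fp$ and $k(\fp')$ is algebraic over $k(\fp)$, which gives (b). Moreover $\fp A'_{\fp'}=\fp'A'_{\fp'}$, so the local rings of the fibre over $\fp'$ are local rings of the fibre over $\fp$.
\end{proof}

\begin{lem}\label{finite}
Let $(A,S,\Lambda)$ be admissible, with $A$ Henselian and excellent. Let $A'$ be the integral closure of $A$ in a finite extension of $\Frac A$ contained in $\bM$, and let $S'$ be the ring generated by $A'$ and $S$. Then $A'$ is Henselian and $(A',S',\Lambda)$ is admissible.
\end{lem}

\begin{proof}
By excellence $A'$ is finite over $A$. Being a domain, it is a Henselian local ring with residue field $\CC$. The ring $S''\doteq A'\otimes_AS$ is finite over $S$ and flat over $A'$. Its maximal ideals contain $\fm_{A'}$, and $S''/\fm_{A'}S''=S/\fm_AS=\CC$. So it is local, with the same completion as $A'$. This completion is normal, because $A'$ is normal and excellent. Hence $S''$ is a normal domain.

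The kernel of the surjection $S''\to S'$ meets $S$ only in $0$, and $S''$ is a domain integral over $S$. So this kernel is zero, and $S'=S''$ is a cover.

Let $\fp'$ be a prime of $A'$ and $\fp\doteq\fp'\cap A$. The extension $k(\fp')/k(\fp)$ is finite and $\hgt\fp'\leq\hgt\fp$, which gives (b). The fibre over $\fp'$ is obtained from the fibre over $\fp$ by this finite extension of scalars, so it is Cohen--Macaulay. Condition (c) is clear.
\end{proof}

\subsection{Invariants}

\begin{lem}\label{inv}
Let $(A,S,\Lambda)$ be admissible. Suppose that $A$ and $S$ are stable under $\cG$, and that $\Frac A$ is stable under $\partial_1,\ldots,\partial_n$. Then $A\cap\cO$ is pure and $A$ is excellent.
\end{lem}

\begin{proof}
The group $\cG$ acts on $S$ through a finite group $G$, and $S^G=\cO$. So $B\doteq A\cap\cO$ is equal to $A^G$. For every ideal $I$ of $B$,
$$I\cO\cap B\subseteq(IS\cap A)\cap B=IA\cap B=I,$$
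where the last equality follows by averaging over $G$. Thus $B$ is pure. By Remark \ref{ff} we have $B=\Frac(A)\cap\cO$, so $B$ is stable under the $\partial_i$. By Lemma \ref{pure} it is regular and excellent. Finally, $A$ is contained in the integral closure of $B$ in the finite separable extension $\Frac A$ of $\Frac B$. Hence $A$ is finite over $B$, and it is excellent.
\end{proof}

\section{Exponentials, logarithms and flatness}

\subsection{Definition of the extension}

In this section $(A,S,\Lambda)$ is admissible, and $h\in\fm_S\setminus\Lambda$ is an element such that $h\in A$ or $e^h\in A$. To treat the two cases together, we define a power series $\varphi$ and elements $x$ and $x_\gamma$ ($\gamma\in\Lambda$) of $\fm_A$:
$$\begin{array}{llll}
\varphi(X)\doteq e^X,& x\doteq h,& x_\gamma\doteq\gamma&\quad\mbox{if } h\in A;\\[2pt]
\varphi(X)\doteq\log(1+X),& x\doteq e^h-1,& x_\gamma\doteq e^\gamma-1&\quad\mbox{otherwise.}
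\end{array}$$
Set $\theta\doteq\varphi(x)$, so that $A[\theta]=A[h,e^h]$. In both cases, for every $\gamma\in\Lambda$,
\begin{equation}\label{nodes}
(x-x_\gamma)S=(h-\gamma)S,\qquad \varphi^{(j)}(x_\gamma)\in A\quad\mbox{for all } j\geq0.
\end{equation}
Let $\Sigma\subseteq A\setminus\{0\}$ be the multiplicative set generated by the elements $x-x_\gamma$. We define
$$D\doteq\Sigma^{-1}A[\theta]\cap S,$$
and we denote by $A\langle h\rangle$ the localization of $D$ at $D\cap\fm_S$.

\subsection{Properties of the extension}

We first study $\theta$ away from the hypersurfaces $x=x_\gamma$.

\begin{lem}\label{trans}
Let $\fp$ be a prime of $A$ disjoint from $\Sigma$, and let $\fP$ be a minimal prime of $\fp S$. Then the class of $\theta$ in $S/\fP$ is transcendental over $k(\fp)$.
\end{lem}

\begin{proof}
By Remark \ref{ff}, $\fP\cap A=\fp$ and $T\doteq S/\fP$ has dimension $r\doteq n-\hgt\fp$. Since $T$ is finite over $\cO$, it has a system of parameters consisting of linear forms in $z$.

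Let $\gamma_1,\ldots,\gamma_k\in\Lambda$ represent a basis of $\Lambda/(\Lambda\cap\fp)$. Their classes in $T$ are linearly independent over $\QQ$. The class of $h$ is not in their span: if $h-\gamma\in\fP$ with $\gamma\in\Lambda$, then $x-x_\gamma\in\fp$ by (\ref{nodes}). Apply Lemma \ref{axloc} to $\gamma_1,\ldots,\gamma_k,h$. All the elements occurring there lie in $k(\fp)(\theta)$, so
$$\td k(\fp)(\theta)\geq r+k+1.$$
On the other hand $\td k(\fp)\leq r+k$ by (b).
\end{proof}

Taking $\fp=0$, we see that $A[\theta]$ is a polynomial ring over $A$.

\begin{lem}\label{away}
The map $\Sigma^{-1}A[\theta]\to\Sigma^{-1}S$ is flat with Cohen--Macaulay fibres.
\end{lem}

\begin{proof}
Let $\fp$ be a prime of $A$ disjoint from $\Sigma$. The fibre $F\doteq S\otimes_Ak(\fp)$ is Cohen--Macaulay, so its associated primes are minimal. By Lemma \ref{trans}, no nonzero element of the polynomial ring $k(\fp)[\theta]$ lies in one of them. Hence $F$ is torsion free, and thus flat, over $k(\fp)[\theta]$. Since $S$ is flat over $A$, the fibrewise criterion for flatness \cite[Tag 00MP]{St} shows that $S$ is flat over $A[\theta]$ at every prime lying over $\fp$.

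The fibre of $A[\theta]\to S$ over a prime lying over $\fp$ is either a localization of $F$, or the quotient of $F$ by an irreducible element of $k(\fp)[\theta]$. Such an element is not a zero divisor on $F$. So in both cases the fibre is Cohen--Macaulay.
\end{proof}

Along the hypersurfaces the opposite happens: on any finite union of them, $\theta$ agrees to any order with an element of $A$.

\begin{lem}\label{newton}
For every $t\in\Sigma$ we have $\theta\in A+tS$.
\end{lem}

\begin{proof}
The divided differences of $\varphi$ are defined by $\varphi[X_1]\doteq\varphi(X_1)$ and
\begin{equation}\label{rec}
(X_{j+1}-X_j)\,\varphi[X_1,\ldots,X_{j+1}]=\varphi[X_1,\ldots,X_{j-1},X_{j+1}]-\varphi[X_1,\ldots,X_j].
\end{equation}
They are symmetric convergent power series. Write $t=(x-x_1)\cdots(x-x_m)$, where each $x_i$ is one of the $x_\gamma$ and repetitions are allowed. Newton's interpolation formula gives the following identity in $S$:
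$$\theta=\sum_{j=1}^m\varphi[x_1,\ldots,x_j]\prod_{i<j}(x-x_i)\;+\;t\,\varphi[x_1,\ldots,x_m,x].$$
It remains to show that $\varphi[x_1,\ldots,x_j]\in A$ for every choice of the $x_i$ among the $x_\gamma$. We use induction on $j$. If all the $x_i$ are equal, this element is $\varphi^{(j-1)}(x_1)/(j-1)!$, which lies in $A$ by (\ref{nodes}). Otherwise we may assume by symmetry that $x_{j-1}\neq x_j$. Then (\ref{rec}) and the inductive hypothesis show that it lies in $\Frac A$. It also lies in $S$, and $\Frac(A)\cap S=A$.
\end{proof}

\begin{lem}\label{modt}
For every $t\in\Sigma$ the map $A/tA\to D/tD$ is an isomorphism.
\end{lem}

\begin{proof}
It is injective because $tD\cap A\subseteq tS\cap A=tA$. Take an element $f/t'$ of $D$, with $f\in A[\theta]$ and $t'\in\Sigma$. By Lemma \ref{newton} we can write
$$f=f_0+tt's,\qquad f_0\in A,\quad s\in S.$$
Then $s=(f-f_0)/(tt')$ lies in $D$. Since $f\in t'S$, we have $f_0\in t'S\cap A=t'A$. Therefore $f/t'=f_0/t'+ts$ lies in $A+tD$.
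\end{proof}

\subsection{Flatness of the extension}

\begin{pr}\label{step}
The ring $A\langle h\rangle$ is Noetherian, and the triple $(A\langle h\rangle,S,\Lambda+\QQ h)$ satisfies {\rm(a)} and {\rm(b)}.
\end{pr}

\begin{proof}
We first prove that $S$ is flat over $D$. Let $N$ be a $D$-module killed by some $t\in\Sigma$. Since $t$ is not a zero divisor on $D$ or on $S$,
$$\Tor_i^D(N,S)=\Tor_i^{D/tD}(N,S/tS).$$
This vanishes for $i\geq1$, by Lemma \ref{modt} and the flatness of $S$ over $A$. Passing to direct limits, the same vanishing holds for every $\Sigma$-torsion module. By Lemma \ref{away} it also holds for every module over $\Sigma^{-1}D=\Sigma^{-1}A[\theta]$.

Now let $N$ be arbitrary, and let $N'$ be its image in $\Sigma^{-1}N$. We have exact sequences
$$0\to N_1\to N\to N'\to0,\qquad 0\to N'\to\Sigma^{-1}N\to N_2\to0,$$
where $N_1$ and $N_2$ are $\Sigma$-torsion. The second one gives $\Tor_1^D(N',S)=0$, and then the first one gives $\Tor_1^D(N,S)=0$.

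Hence $S$ is faithfully flat over $A'\doteq A\langle h\rangle$, and so $A'$ is Noetherian. Clearly $\fm_{A'}S=\fm_S$. Set $\Lambda'\doteq\Lambda+\QQ h$. Let $\fq$ be a prime of $A'$ and $\fp\doteq\fq\cap A$. We have to check the fibre over $\fq$ and the inequality (b) at $\fq$.
\begin{itemize}
\item Suppose that $\fq$ contains some $t\in\Sigma$. By Lemma \ref{modt} the ring $D/tD$ is local, so $A'/tA'=A/tA$. Thus $\fq=\fp A'$ and $k(\fq)=k(\fp)$, and the fibres over $\fq$ and over $\fp$ coincide. Since $\fq S=\fp S$, the heights of $\fq$ and of $\fp$ are both equal, by flatness, to the height of a minimal prime of this ideal. Finally $\Lambda/(\Lambda\cap\fp)$ embeds in $\Lambda'/(\Lambda'\cap\fq)$. So (b) at $\fq$ follows from (b) at $\fp$.
\item Suppose that $\fq\cap\Sigma=\emptyset$. The ring $\Sigma^{-1}A'$ is a localization of the polynomial ring $A[\theta]$. So the fibre over $\fq$ is Cohen--Macaulay by Lemma \ref{away}, and
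$$\hgt\fq+\td k(\fq)=\hgt\fp+\td k(\fp)+1.$$
No element $h-\gamma$ with $\gamma\in\Lambda$ lies in $\fq$, for otherwise $x-x_\gamma\in\fq S\cap A'=\fq$. Hence $\Lambda'\cap\fq=\Lambda\cap\fp$, and the right-hand side of (b) also increases by $1$.\qedhere
\end{itemize}
\end{proof}

\begin{re}\label{roots}
To get (c) as well, it suffices to apply Lemma \ref{etale} to $A\langle h\rangle$. We can either adjoin the roots $e^{h/N}$ of $e^h$, or pass to the Henselization, which contains them. Both choices give an admissible triple.
\end{re}

\section{Division and approximation}

\subsection{Technical lemmas}

We say that a ring $C$ with $\CC[z]\subseteq C\subseteq\bO$ is \emph{closed} if $\Frac(C)\cap\bO=C$ and $C$ is Henselian. The first condition implies that $C$ is local, with maximal ideal $C\cap\bfm$. Simple roots lift uniquely to $\bO$, so an intersection of closed rings is closed. By Remark \ref{ff}, the ring $A$ of an admissible triple is closed if it is Henselian.

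Given $\theta_1,\ldots,\theta_k\in\bO$ and $0\leq j\leq k$, let $A_j$ be the smallest closed ring containing all the $\cG$-conjugates of $\theta_1,\ldots,\theta_j$. It is stable under $\cG$. We call the sequence a \emph{tower} if every $\theta_j$ is either algebraic over $\Frac A_{j-1}$, or equal to $e^x$ or to $\log(1+x)$ for some $x\in A_{j-1}\cap\bfm$. We call $A_k$ the \emph{ring of the tower}.

\begin{lem}\label{tower}
Let $A$ be the ring of a tower. Then $A\subseteq\EE$, and $A\cap\cO$ is pure.
\end{lem}

\begin{proof}
We prove by induction on $j$ that $A_j$ belongs to an admissible triple $(A_j,S,\Lambda)$ with $S$ stable under $\cG$, and that $\Frac A_j$ is a differential subfield of $\EE$. By Lemma \ref{inv} this implies the statement, and also that $A_j$ is excellent.

The ring $A_0$ is the Henselization of $\CC[z]_{(z)}$. So the case $j=0$ follows from Example \ref{base} and Lemma \ref{etale}. Assume the claim for $j-1$. Let $L$ be the field generated over $\Frac A_{j-1}$ by the finitely many conjugates of $\theta_j$.
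\begin{itemize}
\item Suppose that $\theta_j$ is algebraic over $\Frac A_{j-1}$. Then so are its conjugates. Let $A'$ be the integral closure of $A_{j-1}$ in $L$. By Lemma \ref{finite}, $A'$ is Henselian and belongs to an admissible triple, whose cover is stable under $\cG$ by construction. Then $A'=L\cap\bO$ is closed and contains the conjugates of $\theta_j$. It is contained in $\Frac(A_j)\cap\bO=A_j$, so $A'=A_j$.
\item Suppose that $\theta_j=e^x$ or $\theta_j=\log(1+x)$. Let $h_1,\ldots,h_r$ be the conjugates of $x$ in the first case, and of $\theta_j$ in the second. For each $i$, one of $h_i$ and $e^{h_i}$ lies in $A_{j-1}$. We treat the $h_i$ one at a time. If $h_i$ lies in the current space $\Lambda$ we do nothing; otherwise we apply Proposition \ref{step} and take the Henselization. By Remark \ref{roots} we end with an admissible triple $(A',S,\Lambda')$, in which $A'$ is closed and contains the conjugates of $\theta_j$. Each of these operations stays inside the closed ring $A_j$, so $A'=A_j$.
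\end{itemize}
In both cases $L$ is a differential subfield of $\EE$ and $\Frac A_j$ is algebraic over $L$. Hence $\Frac A_j$ is a differential subfield of $\EE$ too.
\end{proof}

In a tower, exponentials are taken only of holomorphic functions, and logarithms only of units. We now show that nothing is lost in this way. The argument is in the style of Risch's structure theorem \cite{Ris}.

\begin{lem}\label{residue}
Let $b_1,\ldots,b_s\in\CC$ be linearly independent over $\QQ$. Suppose that $u_1,\ldots,u_s\in\bM^{\,*}$ and $v\in\bM$ satisfy
$$\sum_lb_l\,\frac{\partial_iu_l}{u_l}=\partial_iv\qquad(i=1,\ldots,n).$$
Then each $u_l$ has the form $c\,e^h$ with $c\in\CC^*$ and $h\in\bfm$.
\end{lem}

\begin{proof}
Choose a cover $S$ whose fraction field contains $v$ and the $u_l$, and let $X$ be the corresponding normal germ. On the smooth locus of $X$ we have the identity of meromorphic forms $\sum b_l\,du_l/u_l=dv$. Let $Y$ be a prime divisor of $X$. At a general point of $Y$ the space $X$ is smooth. Restrict the identity to a small disc transversal to $Y$ at such a point, and take residues. We get $\sum b_l\operatorname{ord}_Y(u_l)=0$, so $\operatorname{ord}_Y(u_l)=0$ for all $l$. Since $S$ is normal, each $u_l$ is a unit of $S$, and every unit has the required form.
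\end{proof}

\begin{lem}\label{alltowers}
Every finite subset of $\cE$ is contained in the ring of a tower.
\end{lem}

\begin{proof}
The concatenation of two towers is a tower, so the rings of towers form a directed family. Let $K\subseteq\bM$ be the union of their fraction fields. Since these rings are closed, it suffices to prove that $\EE\cap\bM\subseteq K$.

The field $K$ is algebraically closed. Indeed, an element algebraic over the fraction field of the ring $A$ of a tower becomes integral after multiplication by a nonzero element of $A$, and the product can be appended to the tower. In the same way, for every $h\in\bfm$,
\begin{equation}\label{both}
h\in K\iff e^h\in K.
\end{equation}

Let $y\in\EE\cap\bM$. By the definition of $\EE$ there is a chain $K=F_0\subset\cdots\subset F_k$ of algebraically closed subfields of $\Omega$, with $y\in F_k$, such that $F_j$ is algebraic over $F_{j-1}(g_j,w_j)$ for an exponential pair $(g_j,w_j)$. One member of this pair lies in $F_{j-1}$. The other one, which we call $\eta_j$, is transcendental over $F_{j-1}$. If $\eta_1,\ldots,\eta_j$ are algebraically independent over $\bM$, then comparing transcendence degrees gives $F_j\cap\bM=K$. So it is enough to prove this independence for $j=k$.

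Suppose that it first fails for $j=i$. Then $F_{i-1}\cap\bM=K$, and Theorem \ref{ros} applies to the first $i$ pairs, with $L=\bM$. The elements $u_l\doteq w^{m^{(l)}}$ and $v\doteq\sum b_l\,(m^{(l)}\cdot g)$ lie in $\bM$ and satisfy the hypothesis of Lemma \ref{residue}. Set $m\doteq m^{(1)}$. We get $w^m=c\,e^h$ with $h\in\bfm$. Differentiating, we see that $m\cdot g-h$ is a constant. So both $w^m$ and $m\cdot g$ lie in $\bM$.

Let $j\leq i$ be the largest index with $m_j\neq0$. One of $g_j,w_j$ lies in $F_{j-1}$, hence one of $m\cdot g$, $w^m$ lies in $F_{j-1}\cap\bM=K$. By (\ref{both}), both lie in $K$. Then both $g_j$ and $w_j$ are algebraic over $F_{j-1}$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{te}\label{main}
Let $V$ be any $\QQ$-vector space of linear forms on $\CC^n$, and let $a\in\CC^n$.
\begin{enumerate}
\item We have $\Frac(R)\cap\cO_a=H_a$. This is an excellent regular local ring with completion $\CC[[z-a]]$, and $\cO_a$ is faithfully flat over it.
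\item Let $\Phi$ be a matrix and $g$ a vector with entries in $H$. If $\Phi y=g$ has a solution with entries in $\CC[[z-a]]$, then $\Phi v=ug$ for some $u\in H$ with $u(a)\neq0$ and some vector $v$ with entries in $H$. Moreover the solutions of $\Phi y=0$ over $\cO_a$ are generated by solutions over $H$.
\item The elements of $\cO_a$ which are quotients of iterated exponential polynomials form an excellent regular local ring with completion $\CC[[z-a]]$, and $\cO_a$ is faithfully flat over it.
\item The ring $\cE$ of elementary germs is an excellent Henselian regular local ring with completion $\CC[[z]]$, and $\cO$ is faithfully flat over it.
\item Let $\hat y\in\CC[[z]]^k$ be a solution of a system of polynomial equations with coefficients in $\cE$. Then for every $N$ the system has a solution $y\in\cE^k$ such that $y\equiv\hat y$ modulo $(z)^N$.
\end{enumerate}
\end{te}

\begin{proof}
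By translation we may assume $a=0$.

For the first statement, suppose at first that $V$ has finite dimension. We prove by induction on $\dim V$ that $(H_0,\cO,V)$ is admissible. For $V=0$ this is Example \ref{base}. Otherwise write $V=\Lambda\oplus\QQ h$, and let $H'$ be the analogue of $H$ for $\Lambda$. By induction $(A,\cO,\Lambda)$ is admissible, where $A\doteq H'_0$. Apply Proposition \ref{step} and adjoin the roots $e^{h/N}$. We get an admissible triple $(A',\cO,V)$ with $\Frac A'=\Frac R$. By Remark \ref{ff},
$$A'=\Frac(R)\cap\cO\supseteq H_0.$$
Conversely, an element of $D$ has the form $f/t$, where $f\in A[e^h]$ and $t$ is a product of linear forms $h-\gamma$. Choose $u\in H'$ with $u(0)\neq0$ and $uf\in H$. The entire function $uf$ is divisible by $t$ near the origin. All the hyperplanes $h=\gamma$ pass through the origin, so it is divisible by $t$ everywhere, and $uf/t\in H$. Thus $D\subseteq H_0$. Since $H_0$ is local with maximal ideal $H_0\cap\fm$, and contains all the $e^{h/N}$, we get $A'=H_0$.

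In particular $H_0=\Frac(R)\cap\cO$ is pure when $V$ has finite dimension. Taking the union over the finite-dimensional subspaces, the same holds for every $V$. This ring is stable under the $\partial_i$, so Lemma \ref{pure} gives the first statement.

The second statement follows. Indeed $\CC[[z]]$ is faithfully flat over $H_0$, so the system has a solution over $H_0$, and we clear denominators. The assertion on $\Phi y=0$ expresses the flatness of $\cO$ over $H$.

For the third statement, let $B$ be the ring in question. Every finite subset of $B$ lies in a field $\CC(z,e^{h_1},\ldots,e^{h_k})$, where
$$h_j\in\CC[z,e^{h_1},\ldots,e^{h_{j-1}}],\qquad h_j(0)=0.$$
Start from Example \ref{base}. For each $h_j$ which is not in the current space $\Lambda$, apply Proposition \ref{step} and adjoin the roots $e^{h_j/N}$. We get an admissible triple $(A,\cO,\Lambda)$ with $A\subseteq B$. By Remark \ref{ff}, $A$ is pure and contains the given finite subset. Hence $B$ is pure. It is stable under the $\partial_i$, and Lemma \ref{pure} applies.

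For the fourth statement, Lemmas \ref{tower} and \ref{alltowers} show that every finite subset of $\cE$ lies in a pure ring contained in $\cE$. So $\cE$ is pure, and Lemma \ref{pure} applies again. Moreover $\cE$ is Henselian, because it is algebraically closed in the Henselian ring $\cO$.

Finally, by the theorem of Popescu \cite{Po} and Rotthaus \cite{Rot}, in an excellent Henselian local ring containing $\QQ$ the solutions of any system of polynomial equations are dense among its solutions in the completion. So the fourth statement implies the fifth.
\end{proof}

\subsection{Applications}

By Example \ref{mult}, a linear system with an entire solution need not have a solution over $H$. However, the zeros of the denominator can be pushed out of any compact set.

\begin{co}
Let $\Phi$ and $g$ have entries in $H$, and let $y$ be an entire solution of $\Phi y=g$. For every compact polydisc $P$ and every $\varepsilon>0$ there is a solution $v/u$, with $u$ and the entries of $v$ in $H$, such that $u$ has no zero on $P$ and $|y-v/u|<\varepsilon$ on $P$.
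\end{co}

\begin{proof}
The holomorphic solutions $(v,u)$ of $\Phi v-ug=0$ form a coherent sheaf. By Theorem \ref{main}, each stalk is generated by solutions over $H$. By coherence and compactness, finitely many such solutions $s_1,\ldots,s_r$ generate the sheaf on an open polydisc containing $P$. By Cartan's Theorem B we can write $(y,1)=\sum\psi_js_j$, with $\psi_j$ holomorphic on this polydisc. Now replace each $\psi_j$ by a Taylor polynomial of large degree.
\end{proof}

Now let $V=\RR^n$ be the space of real linear forms. Then $R$ is the ring of differential-difference operators with constant coefficients on $\RR^n$: the variable $z_i$ acts as $\partial/\partial\xi_i$, and $e^{\lambda}$ acts as $y(\xi)\mapsto y(\xi+\lambda)$. If the Fourier--Laplace transform of a compactly supported distribution is divisible by a polynomial, the quotient is again such a transform \cite[Theorem 7.3.2]{Ho}. So the action of $R$ on distributions extends to an action of $H$ by convolutions. Set
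$$\mathcal{P}_a\doteq\CC[\xi]\,e^{a\cdot\xi},\qquad\mathcal{P}\doteq\bigoplus_{a\in\CC^n}\mathcal{P}_a.$$

\begin{co}
Let $\Phi$ be an $m\times k$ matrix of differential-difference operators with constant coefficients and arbitrary real shifts, and let $g\in\mathcal{P}^m$. The following conditions are equivalent:
\begin{enumerate}
\item the system $\Phi y=g$ has a distribution solution on $\RR^n$;
\item $\rho\,g=0$ for every row $\rho\in H^m$ such that $\rho\,\Phi=0$;
\item the system $\Phi y=g$ has a solution in $\mathcal{P}^k$.
\end{enumerate}
\end{co}

\begin{proof}
Clearly the third condition implies the first, and the first implies the second. An element $f\in H$ acts on $\mathcal{P}_a$ through its Taylor series at $a$:
$$f\cdot\big(p\,e^{a\cdot\xi}\big)=e^{a\cdot\xi}\,f(a+\partial_\xi)\,p.$$
With this action $\mathcal{P}_a$ is the injective hull of the residue field of $\cO_a$. Since $\cO_a$ is flat over $H$, it is an injective $H$-module.

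Assume the second condition. It then holds for each of the finitely many nonzero components $g_a\in\mathcal{P}_a^m$ of $g$. So $\rho\,\Phi\mapsto\rho\,g_a$ is a well defined homomorphism from the row module of $\Phi$ to $\mathcal{P}_a$. Extending it to $H^k$, we get $y_a\in\mathcal{P}_a^k$ with $\Phi y_a=g_a$. The sum of the $y_a$ is the required solution.
\end{proof}

\begin{ex}
The relations over $R$ do not suffice. The system $y'=0$, $y(\xi+1)-y(\xi)=1$ has no solution. It satisfies the condition given by $(e^z-1,\,-z)$, which generates the relations over $R$. It violates the one given by $\big((e^z-1)/z,\,-1\big)$.
\end{ex}

The last application is a local factorization theorem, valid in every codimension.

\begin{co}
Let $I$ be a proper ideal of $\cE$, and let $Z$ be the analytic germ which it defines.
\begin{enumerate}
\item An elementary germ vanishes on $Z$ if and only if one of its powers lies in $I$.
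\item The ideal of each irreducible analytic component of $Z$ is generated by elementary germs.
\end{enumerate}
\end{co}

\begin{proof}
The first statement follows from R\"uckert's Nullstellensatz and from $I\cO\cap\cE=I$.

Let $\fp_1,\ldots,\fp_r$ be the minimal primes of $I$, so that $Z$ is the union of their zero sets. The completion of an excellent Henselian local domain is a domain \cite[18.9.2]{EGA}. Applying this to $\cE/\fp_j$, we see that $\fp_j\CC[[z]]$ is prime. Hence its contraction $\fp_j\cO$ is prime. So the ideal of every irreducible component of $Z$ is one of the $\fp_j\cO$.
\end{proof}

\end{document}
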